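\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\C{\mathbb{C}}
\def\LL{\mathbb{L}}
\def\PP{\mathbb{P}}
\def\Gm{\mathbb{G}_m}
\def\OO{\mathcal{O}}
\def\HH{\mathcal{H}}
\def\UU{\mathcal{U}}
\def\VV{\mathcal{V}}
\def\fa{\mathfrak{a}}
\def\fb{\mathfrak{b}}
\def\fp{\mathfrak{p}}
\def\Sym{\operatorname{Sym}}
\def\Ind{\operatorname{Ind}}
\def\Hom{\operatorname{Hom}}
\def\End{\operatorname{End}}
\def\Pic{\operatorname{Pic}}
\def\val{\operatorname{val}}
\numberwithin{equation}{section}

\begin{document}

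\title[Curves and Jacobians in the Grothendieck ring]{Curves and Jacobians in the Grothendieck ring of varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14C15, 14H40, 14K02, 19A22}
\keywords{Grothendieck ring of varieties, Jacobians, isogenies, motivic measures}

\begin{abstract}
We determine all linear relations among classes of complex curves in the Grothendieck ring of varieties, up to multiplication by a class whose integral Hodge realization has Tate leading term. Two curves are identified exactly when their unpolarized Jacobians have isomorphic powers. We also show that a field-valued motivic measure which sends the affine line neither to 0 nor to a root of unity is an isogeny invariant of abelian varieties away from at most one prime.
\end{abstract}

\maketitle

\section{Introduction}

This note asks how much of a curve, or of an abelian variety, is remembered by its class in the Grothendieck ring of varieties. Let $k$ be an algebraically closed field of characteristic 0. The ring $K = K_0(\mathrm{Var}_k)$ is generated by the classes of varieties over $k$, subject to $[X] = [Y] + [X\setminus Y]$ for closed $Y \subset X$ and $[X][Y] = [X \times Y]$. Write $\LL$ for the class of the affine line. A {\it motivic measure} is a ring homomorphism $\mu$ from $K$ to a field, and we call $\mu$ {\it generic} if $\mu(\LL)$ is neither 0 nor a root of unity. Curves are smooth and projective, and connected unless we say otherwise.

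Shnidman \cite[Thm.\ 1.1]{shnidman} proved, by an argument of Rosen, that a function on abelian varieties which is additive in short exact sequences cannot distinguish isogenous varieties. The ring $K$ does distinguish them, even after inverting $\LL$ and all $\LL^n-1$, by work of Poonen \cite{poonen} and Ekedahl \cite{ekedahl}. Our first result is that a generic measure can do so at only one prime.

\begin{theorem}\label{measure}
Let $\mu$ be a generic motivic measure. There is a set $\Sigma$, either empty or consisting of one prime, with the following properties.
\begin{itemize}
\item[(a)] If there is an isogeny of abelian varieties $A \to B$ of degree prime to $\Sigma$, then $\mu(A) = \mu(B)$.
\item[(b)] If the Jacobians of two curves $C$ and $C'$ of genus $g$ are related by an isogeny of degree prime to $\Sigma$, and $\Sigma$ contains no prime $\leq 4g$, then $\mu(C) = \mu(C')$.
\end{itemize}
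\end{theorem}

Over $\C$, every prime occurs as the exceptional prime of some measure (Proposition \ref{sharp}).

\begin{corollary}\label{nilpotent}
If $A^n \simeq B^n$ for some $n \geq 1$, then $[A] - [B]$ is nilpotent in the Grothendieck ring of stacks $K[\LL^{-1}, (\LL^m-1)^{-1} : m \geq 1]$.
\end{corollary}

\begin{proof}
Let $p$ be a prime. After tensoring homomorphisms with $\Z_p$, the Krull--Schmidt theorem makes $A$ and $B$ isomorphic. Approximating an isomorphism modulo $p$ gives an isogeny of degree prime to $p$. By Theorem \ref{measure}, $[A]-[B]$ lies in every prime ideal.
\end{proof}

Theorem \ref{measure} concerns one measure at a time, and it says nothing about curves when the exceptional prime is small. We would rather have identities in $K$ itself, together with a proof that there are no others. This is a form, in dimension one, of Grothendieck's question of how far $K$ is from the Grothendieck ring of motives \cite[letter of August 16, 1964]{gs}.

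Take $k = \C$ for the rest of the introduction. The known obstruction to such identities is integral Hodge theory. Let $\HH$ be the Grothendieck ring, with respect to direct sums, of torsion-free polarizable integral Hodge structures, tensored with $\Q$. It is graded by weight. Only the Grothendieck ring is tensored with $\Q$ here, so isogenous Hodge structures usually have different classes. Bittner's presentation of $K$ \cite{bittner} gives a ring homomorphism
\[h \colon K \to \HH, \qquad h([X]) = \sum_w (-1)^w\, [H^w(X,\Z)/\mathrm{torsion}]\]
for $X$ smooth and projective; see \cite[\S3]{efimov}. Call $z \in K$ {\it regular} if the component of highest weight of $h(z)$ is $c\,h(\LL)^m$ with $c \in \Q^\times$. The class of a non-empty variety is regular, as is any non-zero polynomial in $\LL$. If $z$ is regular and $zx = 0$, then $h(x) = 0$. Our main result is the converse for curves.

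\begin{theorem}\label{main}
Let $C$ and $C'$ be complex curves, possibly disconnected, with the same number of components. Let $J$ and $J'$ be their Jacobians. The following are equivalent:
\begin{itemize}
\item[(a)] $J^n \simeq J'^n$ as unpolarized abelian varieties, for some $n \geq 1$;
\item[(b)] $h([C]) = h([C'])$;
\item[(c)] $z[C] = z[C']$ in $K$, for some regular $z \in K$.
\end{itemize}
\end{theorem}

Some multiplier is needed, since non-isomorphic connected curves have different classes even modulo $\LL$ \cite{ll}. The theorem accounts for all linear relations among curves:

\begin{corollary}\label{linear}
Let $x$ lie in the $\Z[\LL]$-submodule of $K$ generated by varieties of dimension at most one. Then $h(x) = 0$ if and only if $x$ is killed by a regular class.
\end{corollary}

\begin{proof}
Write $x = f(\LL) + \sum_j \LL^j([C_j] - [C_j'])$, where $C_j$ and $C_j'$ have the same number of components. The $j$th term of the sum has weight $2j+1$, and $f(\LL)$ has only even weights. So if $h(x) = 0$, then $f = 0$ and Theorem \ref{main} applies to each pair. A product of regular classes is regular.
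\end{proof}

\begin{example}
Howe \cite{howe} constructs arbitrarily many plane quartics, together with a hyperelliptic curve, all with the same unpolarized Jacobian. These curves have the same class once the regular classes are inverted. Thus there is no Torelli theorem in this localization of $K$.
\end{example}

\begin{example}
By weak factorization, Corollary \ref{linear} applies to smooth projective rational threefolds. Two of them have the same class after multiplication by a regular class if and only if they have the same second Betti number and their intermediate Jacobians have isomorphic powers.
\end{example}

A weaker conclusion survives for an arbitrary isogeny.

\begin{theorem}\label{zerodiv}
If two complex curves $C$ and $C'$ have isogenous Jacobians, then $[C] - [C']$ is a zero divisor in $K$.
\end{theorem}

Invariants such as $h$ were used in \cite{poonen, ekedahl, efimov, imou} to tell classes apart. In the opposite direction, the closest earlier work is that of Ganz, which we know from its account and extension by Becerra and Lupercio \cite{bl}. Ganz observed that an isomorphism of integral permutation modules gives an isomorphism of tori, and hence a relation in $K$ by R\"okaeus' formula \cite{rokaeus}. Applied to translation actions of $(\Z/p)^2 \times (\Z/q)^2$, this yields square-zero and torsion classes. Proposition \ref{vanishing} below extends his relation to all finite groups, and Theorem \ref{measure}(a) is a short step from his computation.

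The results on curves need a different argument, since an isomorphism of Jacobians comes with no group action relating $C$ to $C'$. Our model is the fact that the zeta function of a curve over a finite field can be recovered from the orders of its Jacobian over extension fields \cite{fried, kedlaya}. The formula relating the two fails in $K$. We show that its error in prime degree $r$ is the same for $C$ and $C'$, provided $r$ is large.

For elliptic curves, the class $z$ in Theorem \ref{main} can be taken to be a polynomial in $\LL$ (Theorem \ref{elliptic}). We do not know whether this holds in higher genus, nor whether the condition on small primes in Theorem \ref{measure}(b) is necessary. Since non-zero integers are regular, Theorem \ref{main} also does not see torsion, such as the class groups in \cite[\S6]{shnidman}.

Section 2 sets up the relations among quotient varieties, and Section 3 applies them to Adams operations. Section 4 contains two algebraic lemmas. Theorem \ref{measure} is proved in Section 5 and Theorem \ref{main} in Section 6. Section 7 treats elliptic curves and deduces Theorem \ref{zerodiv}.

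\section{Relations among quotients}

All varieties will be quasi-projective. Set
\[\Lambda = \Q[\LL^{\pm 1}, (\LL^m - 1)^{-1} : m \geq 1] \qquad \mbox{and} \qquad R = K \otimes_{\Z[\LL]} \Lambda.\]

For a finite group $G$, let $B(G)$ be the Burnside ring of finite $G$-sets, tensored with $\Q$. Sending $X$ to the function $H \mapsto |X^H|$ identifies $B(G)$ with the ring of $\Q$-valued functions on conjugacy classes of subgroups. We write $e_H$ for the indicator function of the class of $H$. For a $G$-variety $W$, define a linear map $\langle -, W\rangle \colon B(G) \to R$ by
\[\langle X, W \rangle = [(X \times W)/G].\]
This pairing is unchanged by inducing from a subgroup, and it is multiplicative for external products. If $\theta$ is inflated from $G/N$, then $\langle \theta, W\rangle = \langle \theta, W/N \rangle$.

A finite group is {\it $p$-hypoelementary} if it has a normal $p$-subgroup with cyclic quotient. This property passes to subgroups and quotients.

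\begin{definition}
An element of $B(G)$ is a {\it $p$-relation} if it vanishes on all $p$-hypoelementary subgroups of $G$.
\end{definition}

The $p$-relations form an ideal and are stable under inflation. We use two standard facts.
\begin{itemize}
\item[(C)] For finite $G$-sets $X$ and $Y$, the difference $X - Y$ is a $p$-relation if and only if $\Z_p[X] \simeq \Z_p[Y]$ as $G$-modules (Conlon; see \cite[\S81]{cr}).
\item[(J)] Two lattices $M$ and $M'$ over an order in a semisimple $\Q$-algebra are isomorphic over every $\Z_p$ if and only if $M^n \simeq M'^n$ for some $n \geq 1$ (Jacobinski \cite{jacobinski}).
\end{itemize}

The next lemma is the formula of \cite{rokaeus}, in the form given in \cite[Lem.\ 2.2]{bl}.

\begin{lemma}\label{torus}
For each finite $G$-set $X$ there is a $T_X \in B(G)[t]$, whose value at $H$ is $\prod_{O \in H \backslash X} (t^{|O|} - 1)$, such that
\[[(\Gm^X \times W)/G] = \langle T_X(\LL), W \rangle\]
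whenever $G$ acts freely on $W$.
\end{lemma}

\begin{proof}
Define recursively $T_X = t^{|X|} - \sum_Y \Ind_{G_Y}^G T_Y$, where $Y$ runs over representatives for the orbits of proper subsets of $X$, and $G_Y$ is the stabilizer of $Y$. The displayed formula follows by stratifying the vector bundle $(\mathbb{A}^X \times W)/G$ according to the set of non-zero coordinates. The values follow by induction, since $\prod_{O \subset Y}(t^{|O|}-1)$, summed over all $H$-stable $Y \subset X$, gives $t^{|X|}$.
\end{proof}

\begin{proposition}\label{vanishing}
If $\theta \in B(G)$ is a $p$-relation for every prime $p$, then $\langle \theta, W\rangle = 0$ in $R$ for every $G$-variety $W$.
\end{proposition}

\begin{proof}
Suppose first that the action is free. We may assume $\theta = e_H$, where $H$ is not $p$-hypoelementary for any $p$. By (C) and (J), some positive multiple of $e_H$ has the form $X - Y$ with $\Z[X] \simeq \Z[Y]$. Then $\Gm^X \simeq \Gm^Y$ equivariantly. Applying Lemma \ref{torus} to the product of $W$ with each finite $G$-set, we find that $\langle \eta\,(T_X - T_Y)(\LL), W\rangle = 0$ for all $\eta \in B(G)$. For $\eta = e_H$ this reads
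\[f(\LL)\,\langle e_H, W \rangle = 0,\]
where $f \in \Z[t]$ is the value of $T_X - T_Y$ at $H$. We have $f \neq 0$, because $|X^H| \neq |Y^H|$ and the polynomials $t^m - 1$ are multiplicatively independent.

Now let $r$ be a prime not dividing $|G|$, and let $\Gamma$ be the group of $r$th roots of unity. Repeat the argument with the group $G \times \Gamma$, the sets $X \times \Gamma$ and $Y \times \Gamma$, the variety $W \times \Gm$, and $\eta = e_{H \times \Gamma} = e_H \times e_\Gamma$. This gives
\[f(\LL^r)\, \langle e_H, W\rangle\, \langle e_\Gamma, \Gm\rangle = 0,\]
and $\langle e_\Gamma, \Gm \rangle = (1 - 1/r)(\LL - 1)$ is a unit. A common root of all the $f(t^r)$ is 0 or a root of unity, so the $f(\LL^r)$ generate the unit ideal of $\Lambda$. Hence $\langle e_H, W \rangle = 0$.

In general, scale $\theta$ so that $\theta = X - Y$. Let $W_N$ be the locus of points with stabilizer exactly $N$, on which $N_G(N)/N$ acts freely. Then
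\[\langle X - Y, W\rangle = \sum_N \langle N\backslash X - N \backslash Y, W_N \rangle,\]
summed over conjugacy classes of subgroups. Since $\Z_p[N \backslash X]$ is the module of $N$-coinvariants of $\Z_p[X]$, fact (C) and the free case show that every term vanishes.
\end{proof}

\begin{definition}
Let $\fa_p \subset R$ be the $\Lambda$-span of all $\langle \theta, W \rangle$ with $\theta$ a $p$-relation. Let $\fb_p \subset R$ be the $\Lambda$-span of all $\langle \theta, W\rangle$ with $\theta$ an $\ell$-relation for every prime $\ell \neq p$. In both cases $G$ and $W$ are arbitrary, and the span is an ideal.
\end{definition}

\begin{corollary}\label{ideals}
We have $\fa_p\fb_p = 0$ and $\fa_p = \sum_{\ell \neq p} \fb_\ell$.
\end{corollary}

\begin{proof}
The first claim is Proposition \ref{vanishing} applied to external products. Clearly $\fb_\ell \subset \fa_p$ for $\ell \neq p$. Conversely, a $p$-relation is a linear combination of the $e_H$ with $H$ not $p$-hypoelementary. A group which is hypoelementary for two primes is abelian with cyclic Sylow subgroups, hence cyclic. So each such $e_H$ is a relation at all primes except possibly one $\ell \neq p$.
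\end{proof}

\section{Adams operations}

Let $A$ be an abelian variety, possibly zero. Let $K(A)$ be the Grothendieck group of varieties over $A$. It is a $K$-algebra under convolution: the product of $X \to A$ and $Y \to A$ is $X \times Y \to A$, given by the sum. We define $R(A) = K(A) \otimes_{\Z[\LL]} \Lambda$, and ideals $\fa_p(A)$ and $\fb_p(A)$ as before, using $G$-invariant maps $W \to A$.

The symmetric powers of a variety over $A$ map to $A$ by summation. The series $Z_X(t) = \sum_n [\Sym^n X]\, t^n$ extends to a homomorphism $x \mapsto Z_x$ from $K(A)$ to $1 + tK(A)[[t]]$. Define additive maps $\psi^r \colon K(A) \to K(A)$ by $tZ_x'/Z_x = \sum_{r \geq 1} \psi^r(x)t^r$. We apply $\psi^r$ to power series coefficientwise.

Let $\pi_r \in B(S_r)$ take the value $r$ on transitive subgroups and 0 on the others. Then
\begin{equation}\label{adams}
\psi^r[X] = \langle \pi_r, X^r \rangle.
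\end{equation}
Indeed, the recursion $n[\Sym^n X] = \sum_{r=1}^n \psi^r[X]\,[\Sym^{n-r} X]$ corresponds to the identity $n = \sum_r \Ind_{S_r \times S_{n-r}}^{S_n}(\pi_r \times 1)$, which says that the sizes of the orbits of a subgroup add up to $n$.

The following lemma is an analogue of Benson's theorem on Adams operations in Green rings \cite{benson}.

\begin{lemma}\label{defect}
There are elements $\theta_r \in B(S_r \times S_r)$ and $\theta_{r,j} \in B(S_{rj})$, which are $p$-relations for all $p \nmid r$, such that for all varieties $X$ and $Y$ over $A$,
\begin{align*}
\psi^r([X][Y]) - \psi^r[X]\,\psi^r[Y] &= \langle \theta_r, X^r \times Y^r \rangle,\\
\psi^r\psi^j[X] - \psi^{rj}[X] &= \langle \theta_{r,j}, X^{rj} \rangle.
\end{align*}
\end{lemma}

\begin{proof}
Let $H$ have a normal $p$-subgroup $H_0$ with cyclic quotient, where $p \nmid r$. On a transitive $H$-set of size $r$ the orbits of $H_0$ all have the same size, so $H_0$ acts trivially. Hence there is at most one such set up to isomorphism, and it has exactly $r$ automorphisms.

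By \eqref{adams}, the first formula holds with $\theta_r = \Ind_{S_r}^{S_r \times S_r}\pi_r - \pi_r \times \pi_r$, where $S_r$ is embedded diagonally. If $H \subset S_r \times S_r$ is intransitive on one of the two sets, both terms vanish at $H$. Otherwise, the first is $r$ times the number of $H$-isomorphisms between the two sets, so both equal $r^2$.

For an $S_j$-set $\xi$ we have $\psi^r\langle \xi, X^j\rangle = \langle \pi_r \cdot \xi^r, X^{rj}\rangle$, computed for the group $S_j \wr S_r$. The value of $\pi_r \cdot \xi^r$ at a subgroup is 0 unless that subgroup is transitive on the $r$ blocks. In that case it is $r\,\xi(H_1)$, where $H_1 \subset S_j$ is the image of the stabilizer of the first block. This description is linear in $\xi$, so we may apply it to $\xi = \pi_j$. Inducing to $S_{rj}$, we get $\psi^r\psi^j[X] = \langle \eta, X^{rj}\rangle$, where $\eta$ vanishes on intransitive subgroups, and its value on a transitive subgroup is $rj$ times the number of invariant partitions into $r$ blocks.

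Suppose our group $H$ is transitive on $rj$ points. The blocks of an invariant partition into $r$ blocks are unions of $H_0$-orbits. These orbits are permuted cyclically, and their number is divisible by $r$. So there is exactly one such partition, and we may take $\theta_{r,j} = \eta - \pi_{rj}$.
\end{proof}

For a power series $f$ with constant term 1, define $\Pi_r f$ by
\[(\Pi_r f)(t^r) = \prod_{\zeta^r = 1} f(\zeta t).\]
Its coefficients are universal polynomials over $\Z$ in those of $f$. The operator $\Pi_r$ is multiplicative. It sends $1 - \alpha t$ to $1 - \alpha^r t$, and $\exp(\sum c_jt^j/j)$ to $\exp(\sum c_{rj}t^j/j)$. Since $Z_x = \exp(\sum \psi^j(x)t^j/j)$, Lemma \ref{defect} gives:

\begin{corollary}\label{congruence}
Let $I = \fa_p(A)$ with $p \nmid r$, or $I = \fb_r(A)$ with $r$ prime. Then $\psi^r \colon K(A) \to R(A)/I$ is a ring homomorphism, and $\psi^r Z_x \equiv \Pi_r Z_x \pmod I$ for all $x \in K(A)$.
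\end{corollary}

Now take $A = 0$. Totaro's lemma \cite[Lem.\ 4.4]{gottsche} says that $Z_{\LL x}(t) = Z_x(\LL t)$, so $\psi^r(\LL x) = \LL^r\psi^r(x)$. Thus $\psi^r$ extends to $R$, semilinearly for the substitution $\LL \mapsto \LL^r$. Part (b) of the next result is the step which turns congruences into identities.

\begin{proposition}\label{error}
\begin{itemize}
\item[(a)] We have $\psi^d(\fa_p) \subset \fa_p$ for all $d$ and $p$.
\item[(b)] If $r$ is prime and $x, y \in K$ are congruent modulo $\fa_r$, then
\[\psi^rZ_x - \Pi_rZ_x = \psi^rZ_y - \Pi_rZ_y \quad \mbox{in } R[[t]].\]
\end{itemize}
\end{proposition}

\begin{proof}
By (C), the ideal $\fa_p$ is spanned over $\Lambda$ by elements
\begin{equation}\label{generator}
\kappa = [(X \times W)/G] - [(X' \times W)/G], \qquad \Z_p[X] \simeq \Z_p[X'].
\end{equation}
Taking tensor powers shows that $X^d - X'^d$ is a $p$-relation for $G \wr S_d$. So $\psi^d\kappa = \langle \pi_d \cdot (X^d - X'^d), W^d\rangle$ lies in $\fa_p$, which proves (a).

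For (b), we claim that for all $\kappa \in \fa_r$, $u \in R$ and $j \geq 1$,
\begin{equation}\label{exact}
\psi^r(\kappa u) = \psi^r(\kappa)\,\psi^r(u) \qquad \mbox{and} \qquad \psi^r\psi^j(\kappa) = \psi^{rj}(\kappa).
\end{equation}
By semilinearity, we may assume that $\kappa$ is as in \eqref{generator} with $p = r$, and that $u = [Y]$. By Lemma \ref{defect}, the differences between the two sides are
\[\langle \theta_r \cdot (X^r - X'^r), W^r \times Y^r\rangle \qquad \mbox{and} \qquad \langle \theta_{r,j}\cdot (X^{rj} - X'^{rj}), W^{rj} \rangle,\]
for the groups $(G \wr S_r) \times S_r$ and $G \wr S_{rj}$. In each product, the second factor is an $r$-relation and the first is a relation at every other prime. Both differences therefore vanish by Proposition \ref{vanishing}.

Now let $\kappa = x - y$. By (a), the series $Z_\kappa$ and $\Pi_rZ_\kappa$ lie in $1 + \fa_r[[t]]$. By \eqref{exact}, we have $\psi^rZ_\kappa = \Pi_rZ_\kappa$ and $\psi^r(Z_yZ_\kappa) = \psi^r(Z_y)\,\psi^r(Z_\kappa)$. Hence
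\[\psi^rZ_x - \Pi_rZ_x = (\psi^rZ_y - \Pi_rZ_y)\cdot \Pi_rZ_\kappa.\]
The first factor on the right has coefficients in $\fb_r$ by Corollary \ref{congruence}, and $\fa_r\fb_r = 0$.
\end{proof}

\section{Two criteria for equality of polynomials}

Let $q$ be a unit in a commutative ring. A polynomial $P$ of degree $2g$ with constant term 1 is {\it $q$-reciprocal} if $P(t) = q^gt^{2g}P(1/qt)$. For any polynomial $P$, set
\[\rho_r(P) = \prod_{\zeta^r = 1,\ \zeta \neq 1} P(\zeta).\]
This is a universal polynomial over $\Z$ in the coefficients of $P$, and $(\Pi_rP)(1) = P(1)\rho_r(P)$.

Both lemmas below use the same device. Suppose we wish to show that two $q$-reciprocal polynomials $P$ and $Q$ over a Noetherian local $\Q$-algebra $\OO$ are equal. We may pass to the Artinian quotients of $\OO$, and then to faithfully flat local extensions. So we may assume that $\OO$ is a finite local algebra over an algebraically closed field $F$, and that
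\[P = \prod_{i=1}^{2g} (1 - \alpha_it), \qquad Q = \prod_{i=1}^{2g}(1 - \beta_it), \qquad \alpha_i, \beta_i \in \OO^\times.\]
We call the $\alpha_i$ and $\beta_i$ the {\it roots}. Let $\Xi \subset F^\times$ be the group generated by their residues, and let $v \colon \Xi \to \Z$ be a homomorphism. For $\alpha \in \OO^\times$ with residue $\bar\alpha \in \Xi$, write $v(\alpha) = v(\bar\alpha)$.

Let $N \geq 1$ kill the torsion of $\Xi$. The functions $m \mapsto m^a\gamma^{Nm}$, for $a \geq 0$ and $\gamma \in \Xi/\mathrm{torsion}$, are linearly independent over $\OO$ as functions of large integers $m$. Their span is therefore a ring with a homomorphism $\sigma$ to $\OO[x^{\pm1}]$, sending $m$ to 0 and $\gamma^{Nm}$ to $x^{v(\gamma)}$. Since $\alpha/\bar\alpha$ is unipotent, $(\alpha/\bar\alpha)^{Nm}$ is a polynomial in $m$ with constant term 1. Hence
\begin{equation}\label{sigma}
\sigma(\alpha^{1+Nm}) = \alpha x^{v(\alpha)}.
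\end{equation}

\begin{lemma}\label{global}
Let $P$ and $Q$ be $q$-reciprocal polynomials of degree $2g$ over a $\Lambda$-algebra, where $q$ is the image of $\LL$. Suppose there is an $N \geq 1$ such that $\rho_r(\Pi_dP) = \rho_r(\Pi_dQ)$ for $1 \leq d \leq 4g$ and all $r \equiv 1 \pmod N$. Then $P = Q$.
\end{lemma}

\begin{proof}
Assume $g \geq 1$. Passing to a finitely generated subalgebra, localizing, and enlarging $N$, we are in the situation above. By reciprocity $\bar q \in \Xi$, and $\bar q$ is not a root of unity. Choose $v$ so that $w = v(q) > 0$, and so that $v$ is non-zero on every root whose residue is not a root of unity.

Fix $d$, put $r = 1 + Nm$, and write $y = x^d$. We have
\[\rho_r(\Pi_dP) = \prod_i \left(1 + \alpha_i^d + \dots + \alpha_i^{d(r-1)}\right).\]
If $\bar\alpha_i$ is a root of unity, the $i$th factor is a polynomial in $m$ with constant term 1, so $\sigma$ sends it to 1. Otherwise $\sigma$ sends it to $(1 - \alpha_i^dy^{v(\alpha_i)})/(1 - \alpha_i^d)$. Let $a$ run over those of the $\alpha_i$ and $\alpha_i^{-1}$ on which $v$ is positive, and define $b$ likewise from the $\beta_i$. Applying $\sigma$ to the hypothesis gives
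\begin{equation}\label{product}
\prod_a \left(1 - a^dy^{v(a)}\right) = \prod_b \left(1 - b^dy^{v(b)}\right)
\end{equation}
up to a unit times a power of $y$. Both sides have constant term 1, so \eqref{product} holds exactly.

For $u, j \geq 1$, let $s_u(j) = \sum_{v(a) = u} a^j - \sum_{v(b) = u} b^j$. We claim that every $s_u$ is identically zero. If not, let $u$ be minimal with $s_u \neq 0$. The coefficient of $y^u$ in the logarithm of \eqref{product} shows that $s_u(d) = 0$ for $1 \leq d \leq 4g$. But $s_u$ satisfies a monic linear recurrence of order at most $4g$, so $s_u = 0$, a contradiction.

For $u \in \Z$, set $P_u = \prod_{v(\alpha_i) = u}(1 - \alpha_it)$ and $P_u^* = \prod_{v(\alpha_i) = u}(1 - \alpha_i^{-1}t)$, and similarly for $Q$. The claim says that
\[P_uP_{-u}^* = Q_uQ_{-u}^* \qquad (u > 0).\]
Reciprocity gives $P = \prod (1 - q\alpha_i^{-1}t)$. The $P_u$ are pairwise coprime, so the uniqueness in Hensel's lemma yields $P_{w-u}(t) = P_u^*(qt)$, and the same holds for $Q$. Thus the finite set $\{u : P_u \neq Q_u\}$ is stable under both $u \mapsto -u$ and $u \mapsto w - u$. Since $w \neq 0$, it is empty.
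\end{proof}

The second lemma uses only large primes $r$, at the price of a multiplier. Its proof adapts the observation of Deligne and Serre that a Frobenius torus contains the homotheties. Let $\UU = \Q[q, a_1, \dots, a_g, b_1, \dots, b_g]$, graded so that $q$ has weight 2, and $a_i$ and $b_i$ have weight $i$. Let $P = 1 + a_1t + \cdots$ and $Q = 1 + b_1t + \cdots$ be the universal $q$-reciprocal polynomials of degree $2g$, so that $a_{2g-i} = q^{g-i}a_i$ and $b_{2g-i} = q^{g-i}b_i$.

\begin{lemma}\label{pure}
Let $\mathfrak e \subset \UU$ be the ideal generated by $(\Pi_rP)(1) - (\Pi_rQ)(1)$, for all primes $r > 4g$. There is an element $z \in \UU$, equal to a power of $q$ plus terms of lower weight, such that $z(a_1 - b_1) \in \mathfrak e$.
\end{lemma}

\begin{proof}
Let $\VV \subset \UU[q^{-1}]$ be the subring spanned by the elements of weight $\leq 0$, and let $\VV_- \subset \VV$ be the ideal spanned by those of weight $<0$. Let $\mathfrak n \subset \UU[q^{-1}]$ be the annihilator of $a_1 - b_1$ modulo $\mathfrak e$. It is enough to show that $\mathfrak n$ meets $1 + \VV_-$.

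If it does not, some prime $\fp \supset \mathfrak n$ is disjoint from $1 + \VV_-$. By Chevalley's extension theorem, the residue field of $\fp$ has a valuation which is non-negative on $\VV$ and positive on $\VV_-$. Then $\val(q) < 0$, and $2\val(a_i) \geq i \val(q)$ for $0 \leq i \leq 2g$, with equality at both ends. The same holds for the $b_i$.

Let $\OO$ be the localization of $\UU[q^{-1}]/\mathfrak e$ at $\fp$. We will show that $P = Q$ over $\OO$, contradicting $\mathfrak n \subset \fp$. Make the reductions above and extend the valuation to $F$. By the Newton polygon, the residue of every root has valuation $\val(q)/2 \neq 0$. So there is a homomorphism $v \colon \Xi \to \Z$ taking the value 1 on every root.

The coordinates of $\prod(1 - \alpha_i^r) - \prod(1 - \beta_i^r)$ in an $F$-basis of $\OO$ are linear recurrence sequences in $r$. By the Skolem--Mahler--Lech theorem \cite{lech}, their common zero set is, up to a finite set, a union of residue classes modulo some $N$. We may assume $N$ kills the torsion of $\Xi$. The zero set contains all large primes, so by Dirichlet's theorem it contains all large $r \equiv 1 \pmod N$. Now \eqref{sigma} gives $P(x) = Q(x)$.
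\end{proof}

\section{Isogeny classes}

Let $C$ be a curve with $s$ components, whose Jacobian $J$ has dimension $g$. Set
\[P_C(t) = Z_{[C] - s[\PP^1]}(t) = (1-t)^s(1 - \LL t)^s\,Z_C(t).\]
By Kapranov's theorem \cite{kapranov}, applied to each component, $P_C$ is an $\LL$-reciprocal polynomial of degree $2g$. Its linear coefficient is $[C] - s[\PP^1]$. Write $J^r_0$ for the kernel of the sum map $J^r \to J$, with its action of $S_r$.

\begin{proposition}\label{classnumber}
We have $P_C(1) = [J]$. If $p \nmid r$, then
\[\rho_r(P_C) \equiv \langle \pi_r, J^r_0\rangle \pmod{\fa_p}.\]
\end{proposition}

\begin{proof}
A base point on each component gives a map $C \to J$. Define $\mathbf P \in K(J)[[t]]$ by the same formula as $P_C$, and let $1_J$ be the class of the identity map of $J$. If $C$ is connected, then for large $n$ the map $\Sym^nC \to J$ is a Zariski locally trivial $\PP^{n-g}$-bundle. Hence $\mathbf P - t^g1_J$ is $(1-t)(1 - \LL t)$ times a polynomial. So $\mathbf P$ is a polynomial with $\mathbf P(1) = 1_J$, and the same follows for any $C$ by multiplying over the components.

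Forgetting the map to $J$ is a ring homomorphism $x \mapsto \bar x$ from $K(J)$ to $K$. It sends $\mathbf P$ to $P_C$, so $P_C(1) = [J]$. A translation shows that $1_J \cdot x = \bar x\, 1_J$ for all $x \in K(J)$. By Corollary \ref{congruence},
\[\psi^r(1_J) \equiv (\Pi_r\mathbf P)(1) = 1_J \cdot \rho_r(\mathbf P) = \rho_r(P_C)\, 1_J \pmod{\fa_p(J)}.\]
Now take the fiber over $0 \in J$. This is an $R$-linear map $R(J) \to R$ which sends $\fa_p(J)$ into $\fa_p$, sends $1_J$ to 1, and sends $\psi^r(1_J)$ to $\langle \pi_r, J^r_0\rangle$.
\end{proof}

\begin{theorem}\label{modp}
Let $C$ and $C'$ be curves, possibly disconnected, and let $J \to J'$ be an isogeny of degree $n$ between their Jacobians. If $p > 4g$ is a prime not dividing $n$, then $P_C \equiv P_{C'} \pmod{\fa_p}$.
\end{theorem}

\begin{proof}
Let $r \equiv 1 \pmod{pn}$, and let $V$ be the kernel of the isogeny $J^r_0 \to J'^r_0$. The group $G = V \rtimes S_r$ acts by affine maps on $J^r_0$ and on the finite set $V$, and
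\[\langle \pi_r, J^r_0\rangle - \langle \pi_r, J'^r_0 \rangle = \langle \pi_r \cdot (V - 1), J^r_0\rangle.\]
We claim that $\pi_r \cdot (V-1)$ is a $p$-relation. Let $H \subset G$ be $p$-hypoelementary, with transitive image in $S_r$. A normal $p$-subgroup of $H$ maps trivially to $S_r$, so it lies in $V$ and is trivial. Thus $H$ is generated by one affine map whose linear part is an $r$-cycle $c$. The fixed points of $c$ in $J^r_0$ are $r$-torsion, so $c - 1$ is bijective on $V$. Hence $H$ has exactly one fixed point in $V$, which proves the claim.

By Proposition \ref{classnumber}, we now have $\rho_r(P_C) = \rho_r(P_{C'})$ in $R/\fa_p$. Let $d \leq 4g$, so that $p \nmid d$. By Proposition \ref{error}(a) and Corollary \ref{congruence}, $\psi^d$ is a ring endomorphism of $R/\fa_p$ which sends $P_C$ to $\Pi_dP_C$ and $P_{C'}$ to $\Pi_dP_{C'}$. So $\rho_r(\Pi_dP_C) = \rho_r(\Pi_dP_{C'})$ in $R/\fa_p$, and Lemma \ref{global} applies.
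\end{proof}

The next lemma handles measures with values in a field of positive characteristic. The argument is that of \cite[\S4]{csy} for additive $p$-derivations.

\begin{lemma}\label{minimal}
If $\fp$ is a minimal prime of $K$, then $K/\fp$ has characteristic $0$.
\end{lemma}

\begin{proof}
If a prime number $\ell$ lies in $\fp$, then $\ell^ax = 0$ for some $x \notin \fp$. We show by induction on $a$ that any $x$ killed by $\ell^a$ is nilpotent, which is a contradiction.

Let $\delta(X)$ be the class of the quotient of $X^\ell$ minus its small diagonal by cyclic permutation. Stratifying shows that $\delta$ extends to a map $K \to K$ with
\[\delta(x+y) = \delta(x) + \delta(y) + \sum_{0 < i < \ell} \frac1\ell\binom{\ell}{i}x^iy^{\ell-i}.\]
In particular $\delta(nx) = n\delta(x) + \frac{n^\ell - n}{\ell}x^\ell$. Taking $n = \ell^a$ with $a \geq 1$, and multiplying by $x$, we get $\ell^{a-1}x^{\ell+1} = 0$.
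\end{proof}

\begin{proof}[Proof of Theorem \ref{measure}]
The kernel of $\mu$ contains a minimal prime $\fp$. It suffices to treat the measure with values in the fraction field of $K/\fp$, which is again generic. By Lemma \ref{minimal}, we may thus assume that $\mu$ takes values in characteristic 0, so that it extends to $R$. Let $\Sigma$ be the set of primes $\ell$ with $\mu(\fb_\ell) \neq 0$. By Corollary \ref{ideals}, $\Sigma$ has at most one element, and $\mu(\fa_p) = 0$ whenever $\Sigma \subset \{p\}$. Part (b) now follows from Theorem \ref{modp}.

For (a), first let $A \to B$ have prime degree $\ell$. The square $G$ of its kernel acts on $A^2$ by translations. The element $G - \sum_L G/L + \ell$ of $B(G)$, with the sum over subgroups of order $\ell$, vanishes on all proper subgroups. So it is a relation at every prime other than $\ell$. Since $\mathrm{SL}_2(\Z)$ permutes the subgroups $L$ transitively, each $A^2/L$ is isomorphic to $A \times B$. As in \cite[\S3]{bl}, we obtain
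\begin{equation}\label{quadratic}
([A] - [B])([A] - \ell[B]) \in \fb_\ell.
\end{equation}
So if $\ell \notin \Sigma$, then $\mu(A)$ is $\mu(B)$ or $\ell\mu(B)$. For any isogeny of degree prime to $\Sigma$, it follows that $\mu(A) = m\mu(B)$ for a positive integer $m$. There is such an isogeny in the other direction as well, so $\mu(B) = m'\mu(A)$ for a positive integer $m'$. Hence $\mu(A) = \mu(B)$.
\end{proof}

\section{Determination of the relations among curves}

From now on $k = \C$. We first record the two facts we need about $h$.

\begin{lemma}\label{powers}
Two abelian varieties $A$ and $B$ satisfy $[H^1(A,\Z)] = [H^1(B,\Z)]$ in $\HH$ if and only if $A^n \simeq B^n$ for some $n \geq 1$.
\end{lemma}

\begin{proof}
One direction is clear. If the classes agree, then $H^1(A)^m \oplus M \simeq H^1(B)^m \oplus M$ for some $m \geq 1$ and some $M$ of weight one. Let $M' = H^1(A) \oplus H^1(B) \oplus M$. The ring $\End(M')$ is an order in a semisimple $\Q$-algebra, and $\Hom(M', -)$ is fully faithful on summands of powers of $M'$. By Krull--Schmidt, the lattices attached to $H^1(A)$ and $H^1(B)$ are isomorphic over every $\Z_p$. Now apply (J).
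\end{proof}

\begin{lemma}\label{weights}
The image under $h$ of the coefficient of $t^i$ in $P_C$ is homogeneous of weight $i$.
\end{lemma}

\begin{proof}
We may assume $C$ is connected. Let $H = H^1(C,\Z)$. We claim that
\[H^w(\Sym^nC, \Z) \simeq \bigoplus_{j \geq 0} (\wedge^{w-2j}H)(-j) \qquad \mbox{for } w \leq n.\]
For $n$ large compared to $w$ and $g$, this is the projective bundle formula. Each $\Sym^nC$ is an ample divisor in $\Sym^{n+1}C$. So restriction is bijective in degrees $w < n$, and injective with torsion-free cokernel in degree $n$. In degree $n$ the ranks agree \cite{macdonald}, and the claim follows.

The principal polarization identifies the dual of $\wedge^iH$ with $(\wedge^iH)(i)$. Poincar\'e duality therefore gives
\[h([\Sym^nC]) = \sum_{i \leq n} (-1)^i[\wedge^iH]\; h(1 + \LL + \dots + \LL^{n-i}).\]
Thus $h(P_C) = \sum_i (-1)^i[\wedge^iH]\,t^i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
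Lemma \ref{powers} shows that (a) and (b) are equivalent. If $z$ is regular, the leading term of $h(z)$ is a unit of the graded ring $\HH$, so $h(z)$ is not a zero divisor. Hence (c) implies (b).

Assume (a). Replacing each curve by $n$ disjoint copies of itself, we may assume $J \simeq J'$. Let $s$ be the number of components and $g = \dim J$, which we may take to be positive. Let $r > 4g$ be prime. By Theorem \ref{modp}, the classes $[C] - s[\PP^1]$ and $[C'] - s[\PP^1]$ are congruent modulo $\fa_r$. Proposition \ref{error}(b) then gives an identity of polynomials over $R$:
\[\psi^rP_C - \Pi_rP_C = \psi^rP_{C'} - \Pi_rP_{C'}.\]
Set $t = 1$. Since $P_C(1) = [J] = P_{C'}(1)$ and $\psi^r$ is additive, we find that
\[(\Pi_rP_C)(1) = (\Pi_rP_{C'})(1) \quad \mbox{in } R, \quad \mbox{for all primes } r > 4g.\]
So the homomorphism $\UU \to R$ defined by $\LL$, $P_C$ and $P_{C'}$ kills the ideal $\mathfrak e$ of Lemma \ref{pure}. That lemma gives a $z_0 \in K \otimes \Q$ such that $z_0([C] - [C']) = 0$ in $R$. By Lemma \ref{weights}, the leading term of $h(z_0)$ is a power of $h(\LL)$. For a suitable non-zero $f \in \Z[t]$, the product $f(\LL)z_0$ comes from a class $z \in K$ which kills $[C] - [C']$ in $K$. This $z$ is regular.
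\end{proof}

\section{The case $g = 1$}

For elliptic curves, Theorem \ref{main} holds with a much simpler multiplier.

\begin{theorem}\label{elliptic}
Let $E$ and $E'$ be elliptic curves. Then $[E] = [E']$ in $R$ if and only if $E \simeq E'$, or $E$ and $E'$ have complex multiplication by the same order.
\end{theorem}

\begin{proof}
Suppose $[E] = [E']$ in $R$. By Lemma \ref{powers} and the proof of Corollary \ref{nilpotent}, for each $p$ there is an isogeny $E \to E'$ of degree prime to $p$. So $\End(E) = \End(E')$. If this ring is $\Z$, then a generator of $\Hom(E,E')$ has degree one.

For the converse, let $V$ and $V'$ be subgroups of $E$ of coprime odd orders. The group $G = (V \times V') \rtimes \{\pm1\}$ acts by affine maps on $E$ and on the finite sets $V$ and $V'$. Let $\epsilon = G/(V \times V')$, and consider
\[\theta = (\epsilon - 2)(V - 1)(V' - 1) \in B(G).\]
If $\theta(H) \neq 0$, then $H$ surjects onto $\{\pm1\}$ and meets both $V$ and $V'$ non-trivially. The order of its commutator subgroup is then not a prime power, so $H$ is not hypoelementary. In $\langle \theta, E\rangle$, the terms not involving $\epsilon$ are multiples of $[\PP^1]$ and cancel. So Proposition \ref{vanishing} gives
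\[[E] - [E/V] - [E/V'] + [E/(V + V')] = 0 \quad \mbox{in } R.\]
This is the counterpart in $R$ of the relation in \cite[Lem.\ 3.1]{shnidman}.

Suppose $\End(E) = \OO$ is an imaginary quadratic order. Any two classes in $\Pic(\OO)$ are represented by ideals of coprime odd norms. Hence $c \mapsto [c * E] - [E]$ is a homomorphism from the finite group $\Pic(\OO)$ to the $\Q$-vector space $R$, and so it is zero. Every curve with endomorphism ring $\OO$ has the form $c * E$.
\end{proof}

Next we show that the exceptional prime in Theorem \ref{measure} cannot be removed.

\begin{proposition}\label{sharp}
Suppose $\End(E) = \Z$, and let $E \to E'$ be an isogeny of prime degree $p$. There is a generic motivic measure with $\mu(E) \neq \mu(E')$.
\end{proposition}

\begin{proof}
It suffices to show that $[E] - [E']$ is not nilpotent in $R$. For this it is enough that $([T] - [T'])^n \neq 0$ in $\HH$ for all $n$, where $T$ and $T'$ are the first cohomology groups. Choose a basis with $T = \langle x, y\rangle$ and $T' = \langle x, py \rangle$.

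The rational Hodge structure $S = \Sym^n T_\Q$ has endomorphism ring $\Q$, and it occurs once in $T_\Q^{\otimes n}$. Taking the image of a lattice in its $S$-isotypic component is an additive functor. It sends $T^{\otimes a} \otimes T'^{\otimes (n-a)}$ to the lattice $L_a$ with basis $p^{\max(0, j-a)}x^{n-j}y^j$, for $0 \leq j \leq n$. Each $L_a$ has endomorphism ring $\Z$, and no two are proportional over $\Z_p$. By Krull--Schmidt over $\Z_p$, their classes are linearly independent. So $\sum_a (-1)^a\binom na[L_a] \neq 0$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{zerodiv}]
By Theorem \ref{modp}, the class $[C] - [C']$ lies in $\fa_p$ for all large $p$. Fix such a $p$, and take $E \to E'$ as in Proposition \ref{sharp}. By \eqref{quadratic}, the class $\kappa = ([E] - [E'])([E] - p[E'])$ lies in $\fb_p$. Hence $f(\LL)\kappa$ kills $[C] - [C']$ in $K$, for some non-zero $f \in \Z[t]$. The weight one component of $h(\kappa)$ is $(p-1)([T] - [T']) \neq 0$, so $f(\LL)\kappa \neq 0$.
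\end{proof}

\begin{remark}
Theorem \ref{measure} fails if we allow $\mu(\LL) = 0$. Fix $E$ with $\End(E) = \Z$. Send a connected smooth projective variety to 1 if its Albanese variety is isomorphic to $E^n$ for some $n \geq 0$, and to 0 otherwise. This is a multiplicative stable birational invariant, so it defines a measure by \cite{ll}. It separates $E$ from every other elliptic curve.
\end{remark}

\end{document}
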